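# A syzygy proof of the lower bound $4n^2-o(n^2)$ for matrix multiplication over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every bilinear algorithm for $n\times n$ matrix multiplication, over any field, uses at least $(4-o(1))n^2$ products. The best previous bound was $3n^2-o(n^2)$, proved by Shpilka over $\mathbb F_2$ and by Landsberg over $\mathbb C$. We regard the products of an algorithm as coordinates of a commutative algebra and count Koszul cycles for a tuple of low-rank matrices. An algorithm of quadratic length has many relations among its first-input forms. These relations turn syzygies of the second input into new cycles. Each direction in the row space of the second input then contributes two independent families of cycles, whose normalized dimensions add up to nearly $4n$ at least. The same argument gives $(1-o(1))(\sqrt l+\sqrt m)^2n$ for the format $\langle l,m,n\rangle$ when the three dimensions are comparable.

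## 1. Introduction

The rank of matrix multiplication is the least number of products in a bilinear algorithm, and its growth determines the exponent $\omega$. Upper bounds have improved steadily, from Strassen's $n^{\log_2 7}$ [18] to the recently announced $n^{9/4+o(1)}$ over $\mathbb C$ [15]. Lower bounds have reached only $3n^2-o(n^2)$. To leading order this is the sum of the dimensions of the two inputs and the output, which is the most that successive substitutions can remove.

Yang et al. [21] studied the $3\times3$ case over $\mathbb F_2$ by turning constraints on the first factors of a decomposition into identities involving the other factors. We follow that plan for large $n$, with different constraints and identities. The constraints are quadratic relations among the first-input forms. The identities are syzygies of the products.

Write $R_{\mathbb F}(\langle l,m,n\rangle)$ for the rank over $\mathbb F$ of multiplying an $l\times m$ matrix by an $m\times n$ matrix.

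**Theorem 1.1.** *Over every field $\mathbb F$,*
$$R_{\mathbb F}(\langle n,n,n\rangle)\ \ge\ (4-o(1))\,n^2 .$$

No symmetry, sparsity or coefficient condition is placed on the algorithm, and the proof uses no computer calculation.

### 1.1. The syzygy mechanism

An algorithm with $r$ products embeds both inputs in the algebra $D=\mathbb F^r$ and recovers $XY$ linearly from the coordinatewise product $X\cdot Y$. Take $k$ first inputs $x_1,\dots,x_k$ of low rank, and form their Koszul complex $D\otimes\Lambda(\mathbb F^k)$, with differential $\partial$. Away from the common zeros of the $x_i$, its cycles of degree $p$ form a space of dimension at most $r\binom{k-1}{p}$.

There are two sources of cycles. If $\beta$ has second inputs as coefficients, the algorithm sends the boundary $\partial\beta$ essentially to zero, because the $x_i$ have low rank. If instead $\partial\beta=0$, then $X\cdot\beta$ is a cycle for every $X$, and the algorithm sends it to $X\beta$.

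Suppose that a direction in the row space of the second input has a threshold degree $p$. Above $p$ the map $\partial$ is injective on it, and at $p$ cycles appear. The direction should then supply $n\binom{k}{p+1}$ cycles of the first kind and $n\binom kp$ of the second. After normalization its contribution is
$$n\Big(\frac{k}{p+1}+\frac{k}{k-p}\Big)\ \ge\ \frac{4k}{k+1}\,n, \tag{1.1}$$
whatever the threshold. Summing over $n$ directions suggests the theorem.

Two things must be proved. The cycles of the second kind must fill all of $\Lambda^p$. Also, a boundary counted at one threshold must not repeat a cycle counted at another. We obtain both by enlarging the supply of cycles until it is closed under two operations:

1. mixing the coordinates of $\Lambda^p$;
2. treating $\beta$ as a new syzygy whenever $\partial\beta$ has already been counted.

The relations that make these operations possible exist because $r=O(n^2)$.

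### 1.2. Background and related methods

Brockett and Dobkin proved the bound $2n^2-1$ [4]. The leading constant $5/2$ is due to Bshouty over $\mathbb F_2$ [6] and to Bläser over every field [2]. Shpilka reached $3$ over $\mathbb F_2$ by a coding argument [17]. Landsberg reached $3$ over $\mathbb C$ [10] by combining substitution with the Koszul flattenings of [11], and Massarenti and Raviolo improved the error term [13]. For $3\times3$ matrices over $\mathbb F_2$, the bound $21$ of Wang [20] and Yang et al. [21] has since been raised to $22$ [16] and to the exact value $23$ [19].

Our complex and its binomial normalization are those of [11]. Koszul flattenings use the rank of a differential built from the tensor alone, and no linear flattening of an $N\times N\times N$ tensor proves more than $2N-1$ [12]. Here we study kernels inside the algebra of the decomposition, as in Green's Koszul cohomology [9].

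The systems of Section 5 are iterated mapping cones, and the cycles they produce are a form of Massey product. Lemma 3.1 is the rank-variation argument going back to Flanders [8]. Proposition 4.1 is modelled on the Dvoretzky–Milman theorem [14], with rank in place of a norm. Its proof uses the multiplicity Schwartz–Zippel lemma of [7].

Section 2 sets up the algebra and the complex. Section 3 shows that low-rank matrices generate nearly all products, and Section 4 selects the matrices we use. Section 5 constructs the cycles, and Section 6 counts them. Section 7 gives further consequences.

## 2. Tensor conventions and Koszul cycles

Let $\mathbb K$ be an algebraically closed extension of $\mathbb F$ of uncountable transcendence degree. All vector spaces are over $\mathbb K$. Put $N=n^2$ and consider a decomposition
$$XY=\sum_{t=1}^r\langle A_t,X\rangle\langle B_t,Y\rangle\,C_t,\qquad A_t,B_t,C_t\in M_n(\mathbb F),$$
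where $\langle A,X\rangle=\sum A_{ij}X_{ij}$. It remains valid over $\mathbb K$.

Let $D=\mathbb K^r$, with coordinatewise product denoted by a dot. Identify a first input $X$ with $(\langle A_t,X\rangle)_t\in D$, and a second input $Y$ with $(\langle B_t,Y\rangle)_t\in D$. Write $\mathcal A=M_n(\mathbb K)$ for the space of first inputs. Juxtaposition denotes the matrix product. Thus the map $\xi\mapsto\sum_t\xi_tC_t$ sends $X\cdot Y$ to $XY$.

A product of subspaces means the span of the products. We write
$$V\subset_eW\quad\text{if}\quad \dim V/(V\cap W)\le e .$$
These errors add under sums and chains of inclusions. They do not grow under linear maps.

Suppose that Theorem 1.1 fails. Then for some $c>0$ there are infinitely many $n$ having a decomposition with $r\le(4-c)N$. Fix a nonprincipal ultrafilter on these $n$. Limits and the symbols $o$ and $O$ refer to it, and statements about $n$ are meant for a set of $n$ belonging to it. Constants do not depend on $n$. We will prove $\lim r/N\ge4$.

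### 2.1. The Koszul complex

Fix $k\ge2$. Let $\Lambda$ be the exterior algebra on $e_1,\dots,e_k$, with contractions $\iota_1,\dots,\iota_k$. For a subspace $W$, put $\iota W=\sum_i\iota_iW$.

For $x\in\mathcal A^k$ define $\partial=\sum_i x_i\iota_i$ on $D\otimes\Lambda$, where $x_i$ acts by multiplication in $D$. Then
$$\partial^2=0,\qquad \partial\iota_i=-\iota_i\partial,\qquad \partial(e_i\wedge\xi)=x_i\cdot\xi-e_i\wedge\partial\xi .$$
Let $\Omega$ be the set of $t$ with $\langle A_t,x_i\rangle=0$ for all $i$. A *cycle* is an element of $\ker\partial$. It is *proper* if its coordinates in $\Omega$ vanish.

**Lemma 2.1 (Shadow inequality).** *Every proper cycle of degree $k$ is zero. If $W$ is a space of proper cycles of degree $p+1\le k-1$, then*
$$\frac{\dim\iota W}{\binom{k-1}{p}}\ \ge\ \frac{\dim W}{\binom{k-1}{p+1}} .$$

*Proof.* After a change of basis in $\mathbb K^k$, we may assume that $x_k$ is nonzero at every coordinate outside $\Omega$. Write a proper cycle as $\xi'+e_k\wedge\xi''$, with $\xi',\xi''$ not involving $e_k$. If $\xi'=0$, then $x_k\cdot\xi''=0$, so $\xi''=0$. Hence projection to $\xi'$ is injective on proper cycles, which proves the first assertion.

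The projection commutes with $\iota_i$ for $i<k$. Order the monomials $(t,S)$, $S\subseteq\{1,\dots,k-1\}$, first by $t$ and then lexicographically. If $(t,S)$ is the leading monomial of $\xi'$ and $i\in S$, then $(t,S\setminus\{i\})$ is the leading monomial of $\iota_i\xi'$.

By double counting, a family of $(p+1)$-subsets of a $(k-1)$-set has a shadow of at least the same density [3]. Apply this for each $t$. ∎

### 2.2. Defects

Subfields $L\subset\mathbb K$ will contain $\mathbb F$ and be algebraically closed. We write $L(z)$ for the smallest such field containing $L$ and the coordinates of $z$.

If $z$ lies in a vector space $V$ defined over $L$, its *defect* in $V$ over $L$ is
$$\dim V-\operatorname{trdeg}_LL(z).$$
A point of defect zero is *generic*. We use three standard facts.

- The defect of $(z,z')$ over $L$ is that of $z$ over $L$ plus that of $z'$ over $L(z)$.
- Adjoining $c$ scalars to $L$ increases a defect by at most $c$.
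- A closed set defined over $L$ and containing a point of defect $c$ has a component of codimension at most $c$.

## 3. Generation by low-rank matrices

**Lemma 3.1 (Rank variation).**

1. *For matrices $\Xi_0,\Xi_1$ and generic $\lambda$, the rank of $\Xi_0+\lambda\Xi_1$ is at least $\operatorname{rank}\Xi_0$ plus the rank of the map $\ker\Xi_0\to\operatorname{coker}\Xi_0$ induced by $\Xi_1$.*
2. *Let $\Xi(z)$ be a matrix linear in $z\in V$ and defined over $L$. If $z$ has defect $c$ over $L$, there is $V'\subseteq V$ of codimension at most $c$ such that $\Xi(z')\ker\Xi(z)\subseteq\operatorname{im}\Xi(z)$ for all $z'\in V'$.*

*Proof.* For (1), put $\Xi_0$ in the form $\operatorname{diag}(1,0)$. The Schur complement is $\lambda$ times the induced map, plus terms of higher order in $\lambda$.

For (2), let $L_1$ be the field generated by $z$ over $L$, without taking algebraic closure. The $L$-derivations $\delta:L_1\to\mathbb K$ form a space of dimension at least $\dim V-c$, and $\delta$ is determined by $\delta z$. Let $V'$ consist of the vectors $\delta z$. The kernel of $\Xi(z)$ has a basis of vectors $\gamma$ over $L_1$. Differentiating $\Xi(z)\gamma=0$ gives $\Xi(\delta z)\gamma=-\Xi(z)\delta\gamma$. ∎

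**Lemma 3.2 (Few generators).** *Let $\mu:V\times Y\to W$ be bilinear, and let $V_1,\dots,V_h\subseteq V$ be subspaces, all defined over $L$. Suppose that each $z_i\in V_i$ has defect at most $c$ in $V_i$ over $L(z_1,\dots,z_{i-1})$. Then for some $i$ the subspace*
$$Y'=\Big\{y:\mu(z_i,y)\in\sum_{j<i}\mu(z_j,Y)\Big\}$$
*has codimension at most $(\dim W)/h$, and*
$$\mu(V',Y')\subseteq\sum_{j\le h}\mu(z_j,Y)$$
*for some $V'\subseteq V_i$ of codimension at most $c$.*

*Proof.* The codimensions of the $h$ candidates for $Y'$ sum to at most $\dim W$. Choose the smallest. Apply Lemma 3.1(2) to the map $Y\to W/\sum_{j<i}\mu(z_j,Y)$ given by $z_i$. ∎

The *cross* of vectors $f_1,\dots,f_m,g_1,\dots,g_m\in\mathbb K^n$ is the subspace of $\mathcal A$ spanned by all $f_ig^T$ and $fg_j^T$, with $f,g$ arbitrary. We call $m$ its size.

The next lemma supplies the relations used later. We will apply it with $\dim W=O(N)$ and $m$ proportional to $n$.

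**Lemma 3.3 (Cross generation).** *Let $\nu:\mathcal A\otimes\mathbb K^M\to W$ be linear and defined over $L$. Let $\mathcal C$ be a cross of size $m$ whose $2m$ vectors have joint defect at most $c$ over $L$. There are subspaces $G\subseteq\mathbb K^M$ and $\mathcal A'\subseteq\mathcal A$ with*
$$\operatorname{codim}G\le\frac{2\dim W}{m^2},\qquad \operatorname{codim}\mathcal A'\le2n\Big(\frac{4c}{m}+M^2\Big),$$
*such that $\nu(\mathcal A'\otimes G)\subseteq\nu(\mathcal C\otimes\mathbb K^M)$.*

*Proof.* Let $\mathcal C_{ij}$ be spanned by the matrices $f_{i'}g^T$ with $i'<i$ and $fg_{j'}^T$ with $j'<j$. Put
$$G_{ij}=\{v\in\mathbb K^M:\nu(f_ig_j^T\otimes v)\in\nu(\mathcal C_{ij}\otimes\mathbb K^M)\}.$$
The space $\mathcal C_{ij}$ contains $f_{i'}g_{j'}^T$ whenever $(i',j')$ precedes $(i,j)$ lexicographically. Hence $\sum_{i,j}\operatorname{codim}G_{ij}\le\dim W$.

Let $c_{ij}$ be the defect of $(f_i,g_j)$ over $L(f_{<i},g_{<j})$. It is the defect of $f_i$ over this field plus the defect of $g_j$ over $L(f_{\le i},g_{<j})$. For fixed $j$ the first terms sum to at most $c$. For fixed $i$ the second terms do too. So $\sum c_{ij}\le2mc$.

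By averaging, some pair $(i,j)$ has $\operatorname{codim}G_{ij}\le2(\dim W)/m^2$ and $c_{ij}\le4c/m$. Set $G=G_{ij}$ and
$$\mathcal A'=\{a:\nu(a\otimes G)\subseteq\nu(\mathcal C_{ij}\otimes\mathbb K^M)\}.$$
This space contains $f_ig_j^T$. It is defined over a field $L'$ obtained from $L(f_{<i},g_{<j})$ by adjoining at most $M^2$ scalars. Over $L'$, the pair $(f_i,g_j)$ has defect at most $c'=4c/m+M^2$.

Consider the vectors $f$ for which $\{g:fg^T\in\mathcal A'\}$ has codimension at most $c'$. They form a closed set defined over $L'$, and this set contains $f_i$. Its span therefore has codimension at most $c'$. Choose a basis of $\mathbb K^n$ with all but at most $c'$ members in this set. This gives $\operatorname{codim}\mathcal A'\le nc'+c'n$. ∎

**Lemma 3.4 (Small complements).** *If $\mathcal A'\subseteq\mathcal A$ has codimension at most $\kappa^2N$, then $\mathcal A=\mathcal A'+\mathcal C$ for a cross $\mathcal C$ of size at most $\kappa n+1$.*

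*Proof.* View the annihilator of $\mathcal A'$ as a space $\mathcal S$ of bilinear forms $\varphi(f,g)$. Choose $f$ generic, and let $\rho$ be the rank of $\varphi\mapsto\varphi(f,\cdot)$ on $\mathcal S$.

If $\rho>\kappa n$, record $f$, replace $\mathcal S$ by the kernel, and repeat. This happens at most $\kappa n$ times.

If $\rho\le\kappa n$, Lemma 3.1(2) shows that for $\varphi$ in the kernel, every $\varphi(f',\cdot)$ lies in the $\rho$-dimensional image. Record $f$, together with $\rho$ vectors $g$ that separate this image.

No nonzero form in the original $\mathcal S$ annihilates the cross of the recorded vectors. ∎

## 4. Generic data and almost constant rank

### 4.1. The generic data

Fix $0<\varepsilon<1/4$ and an integer $\ell$, which will be the number of stages. Choose the following data, with all coordinates algebraically independent over $\mathbb F$.

- **(a)** Vectors $f_j,g_j$ for $1\le j\le\varepsilon n$. Let $\mathcal A_j$ be the cross of the first $j$ pairs.
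- **(b)** Vectors $f_{ji},g_{ji}$ for $i\le j\le\varepsilon n$. They define $z_j=\sum_{i\le j}(f_ig_{ji}^T+f_{ji}g_i^T)$, a generic element of $\mathcal A_j$.
- **(c)** For each stage $0\le e<\ell$, the vectors of a cross $\mathcal C_e$ of size $\lfloor\varepsilon n/\ell\rfloor$.
- **(d)** For each stage, a sequence of matrices, of which boundedly many will be used.

Let $\mathcal Z$ be the sum of the crosses in (a) and (c). It is a cross of size at most $2\varepsilon n$. Let $I$ be the quotient of $\mathbb K^n$ by its vectors $f$, and let $J$ be the subspace annihilated by its vectors $g$. Then
$$\dim I=\dim J\ge(1-2\varepsilon)n .$$

We use only second inputs in $\mathcal B=J\otimes\mathbb K^n$, where the factor $\mathbb K^n$ is the row space. We read outputs in $I\otimes\mathbb K^n$. The decomposition gives a linear map $\tau:D\to I\otimes\mathbb K^n$ with
$$\tau(X\cdot Y)=XY\ \text{ in } I\otimes\mathbb K^n,\qquad \tau(\mathcal Z\cdot\mathcal B)=0 . \tag{4.1}$$

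During the proof we declare $O(n)$ further scalars to be *parameters*. They may depend on everything. Since there are so few of them, the following holds.

> **(G)** Any part of the generic data has defect $o(N)$ over the field generated by the parameters and the remaining data.

### 4.2. Fans

Let $U_0$ be the span of the $z_j$. The *level* of a nonzero vector $\sum\lambda_jz_j$ is the largest $j$ with $\lambda_j\ne0$.

Let $\mathcal I\subseteq(0,\varepsilon)$ be an open interval. A *fan* over $\mathcal I$ is a subspace $U\subseteq U_0$, given for each $n$, with the following property. For every nonempty open subinterval of $\mathcal I$, the number of levels $j$ occurring in $U$ with $j/n$ in that subinterval tends to infinity. A *subfan* is a subspace that is a fan over a subinterval. The space $U_0$ is a fan over $(0,\varepsilon)$.

We use the following result [7]: *if a nonzero polynomial of degree $d$ in $v$ variables vanishes to order at least $\mu$ at every point of $\Gamma^v$, with $\Gamma\subset\mathbb K$ finite, then $\mu|\Gamma|\le d$.*

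**Proposition 4.1 (Almost constant rank).** *Let $U$ be a fan, and fix $h\ge1$ and $\eta>0$. Let $\Xi(y)$ be a matrix with $O(N)$ rows and columns whose entries are affine-linear in $y\in U^h$. Assume $\operatorname{rank}\Xi(\lambda y)=\operatorname{rank}\Xi(y)$ for $\lambda\ne0$. Then there is a subfan $U'$ such that*
$$\operatorname{rank}\Xi(y')\le\operatorname{rank}\Xi(y)+\eta N$$
*for every $y'\in(U')^h$ and every linearly independent tuple $y\in(U')^h$.*

*Proof.* Let $\rho(U)$ be the maximum rank on $U^h$. Passing to a subfan, assume that $\lim\rho(U)/N$ is within $\eta/3$ of its infimum over all subfans. Choose $\Gamma\subset\mathbb K$ of constant size such that $|\Gamma|\eta N/3$ exceeds the number of rows of $\Xi$.

Divide the interval of $U$ into $2b$ equal parts. Let $b\to\infty$ so slowly that each part contains more than $hb|\Gamma|^{hb}$ levels of $U$. Let $V_0\subset V_1\subset\dots\subset V_{2b}$ be the filtration of $U$ by level at the division points.

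Choose $w=(w_1,\dots,w_b)$ generic in $\prod_jV_{b+j}$, over a field of definition of $\Xi$ and the $V_j$. Its span $U'$ is a fan over the upper half of the interval.

Suppose some independent $y\in(U')^h$ has $\operatorname{rank}\Xi(y)\le\rho:=\rho(U)-\eta N$. Write $y=\gamma w$, with $\gamma$ an $h\times b$ matrix of rank $h$. Adjoining $\gamma$ to the field gives $w$ defect at most $hb$. Hence the closed cone
$$\Big\{w'\in\prod_jV_{b+j}:\operatorname{rank}\Xi(\gamma w')\le\rho\Big\}$$
has a component of codimension at most $hb$. Intersect this component with the subspace $(V_b)^b$ and apply $\gamma$. We obtain an irreducible closed cone $\mathcal Y\subseteq(V_b)^h$, of codimension at most $hb$, on which $\Xi$ has rank at most $\rho$.

Now impose on $w'\in V_1\times\dots\times V_b$ the conditions $\gamma'w'\in\mathcal Y$ for all $\gamma'\in\Gamma^{h\times b}$. The solution set contains $0$, and its components have codimension at most $hb|\Gamma|^{hb}$. So some solution has $w'_j\notin V_{j-1}$ for all $j$. Its span $U''$ is a fan over the lower half of the interval.

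A minor of $\Xi(\gamma'w')$ of order greater than $\rho+\eta N/3$ is a polynomial in $\gamma'$. It vanishes to order greater than $\eta N/3$ throughout $\Gamma^{h\times b}$, so it is identically zero. Thus $\rho(U'')\le\rho(U)-2\eta N/3$, contradicting the choice of $U$. ∎

The conclusion passes to subfans, so it can be arranged for finitely many matrices at once.

**Lemma 4.2 (Common zeros).** *Suppose that $x_1\in U_0$ has level at least a positive constant times $n$, and that its coefficients are parameters. Then the forms $\langle A_t,\cdot\rangle$, $t\in\Omega$, span a space of dimension $o(N)$.*

*Proof.* Let $j$ be the level. By (G), $x_1$ has defect $o(N)$ in $\mathcal A_j$ over the field generated by (a). The forms are defined over $\mathbb F$ and vanish at $x_1$. So their span has rank $o(N)$ on $\mathcal A_j$, and hence on $\mathbb K^n\otimes\operatorname{span}(g_1,\dots,g_j)$.

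The $g_i$ are generic over $\mathbb F$, so the same bound holds for every $j$-dimensional subspace in place of their span. Boundedly many such subspaces span $\mathbb K^n$. ∎

## 5. From relations to cycles

### 5.1. Systems and readers

**Definition 5.1.** A *system* of size $\sigma$ is a $\sigma\times\sigma$ matrix $d$ with entries in $\mathcal A$, together with integer depths $\delta_1,\dots,\delta_\sigma\ge0$, such that $d_{cc'}=0$ unless $\delta_{c'}=\delta_c+1$.

A *reader* for it consists of a row $o\in\mathbb F^\sigma$, a subspace $V\subseteq\mathcal A$, and a linear map $s$ from $V$ to rows in $\mathcal A^\sigma$. We require that $o$ and all $s(a)$ are supported in depth zero, and that
$$s(a)\cdot d=0\ \text{ in }D^\sigma,\qquad s(a)-ao\in\mathcal Z^\sigma . \tag{5.1}$$

Given $x\in\mathcal A^k$ and $0\le p\le k$, a *chain of degree $p$* is a column $\gamma$ with $\gamma_c\in\mathcal B\otimes\Lambda^{p-\delta_c}$. Put
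$$Z_p=\{\gamma:\partial\gamma=d\cdot\gamma\},\qquad O_p=oZ_p\subseteq\mathcal B\otimes\Lambda^p .$$
We call $O_p$ the space of *outputs*. By (4.1) and (5.1), for $\gamma\in Z_p$,
$$\partial(s(a)\cdot\gamma)=0,\qquad \tau(s(a)\cdot\gamma)=a\,(o\gamma). \tag{5.2}$$
Thus a reader produces cycles from outputs, although the outputs need not be cycles themselves.

Elements of $\iota Z_p$ satisfy $(\partial+d)\gamma=0$. Changing the signs of their odd-depth components gives elements of $Z_{p-1}$. Consequently
$$\iota(s(a)\cdot Z_p)=s(a)\cdot\iota Z_p\subseteq s(a)\cdot Z_{p-1}. \tag{5.3}$$

### 5.2. The relations at one stage

Put $\theta=\varepsilon^2/(2\ell^2)$, so that the squared size of each $\mathcal C_e$ is at least $\theta N$. Fix $0<\eta\le\theta/(8\ell)$. We build systems in stages and choose $x$ only at the end.

At the start of stage $e$ we have a fan $U$ over an interval $\mathcal I$, and a system of constant size $\sigma$ with a reader. We maintain two conditions.

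- $\operatorname{codim}V\le e\eta N$.
- The system and reader are defined over the field $L$ generated by the parameters so far, the data (a) and (b) with $j\le n\inf\mathcal I$, and the data (c) and (d) of earlier stages.

At stage $0$ take $U=U_0$, $\sigma=1$, $d=0$, $o=1$, $V=\mathcal A$ and $s(a)=a$.

Let $\mathcal C'$ be the cross of those pairs $(f_j,g_j)$ with $j/n$ in the lower half of $\mathcal I$. Its size is at least $\theta'n$ for a constant $0<\theta'<1$. Spaces of chains, even with coefficients in $D$, have dimension at most $c_\sigma N$, where $c_\sigma=2^{k+2}\sigma$. Choose integers
$$h\ge\max\Big(\frac{8\sigma}{\theta'^2},\frac{c_\sigma}{\eta}\Big),\qquad H\ge\max\Big(\frac{16\sigma}{\theta},\frac{128h\sigma}{\theta'\eta}\Big),$$
and put $M=2H$ and $\eta'=\eta/(4kMH)$.

For each $p$, consider $\partial-d$ on chains of degree $p$ as a matrix depending on $x$. For $j\le H$ consider also the matrix $\Xi_j(x,y_1,\dots,y_j)$ of the map
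$$(\gamma_{ab})_{a\le j,\,b\le k}\ \longmapsto\ \Big(\big((\partial-d)\gamma_{ab}\big)_{a,b},\ \sum_{a,b}y_a\cdot\iota_b\gamma_{ab}\Big).$$
Its rank is
$$\operatorname{rank}\Xi_j=jk\operatorname{rank}(\partial-d)+\dim\sum_{a\le j}y_a\cdot\iota Z_p . \tag{5.4}$$

Multiplying all arguments by $\lambda\ne0$ does not change these ranks, as one sees by rescaling components of depth $\delta$ by $\lambda^\delta$. Regard $U$ as a fan over the upper half of $\mathcal I$, and apply Proposition 4.1 with accuracy $\eta'$ to all these matrices. Let $U^+$ be the resulting subfan.

Choose $u_1,\dots,u_M\in U^+$ with distinct levels $j$ such that $j/n$ lies in the lower half of the interval of $U^+$. Declare their coefficients parameters. The next stage will use $U^+$ over the upper half of that interval. Put
$$S=\sum_{l\le M}u_l\cdot s(V\cap\mathcal C_e)\subseteq D^\sigma .$$

**Lemma 5.2 (Relations).** *After a change of basis in the span of the $u_l$, there are a subspace $V_0\subseteq V$ and elements $a_1,\dots,a_h\in V_0$ with the following properties.*

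1. *$V_0$ is defined over $L(u)$ and has codimension at most $\eta N$ in $V$.*
2. *The tuple $(a_i)$ has defect $o(N)$ in $V_0^h$ over the field generated by all parameters and all generic data other than the stage-$e$ matrices in (d).*
3. *The following subspace has codimension at most $\eta N$ in $V$:*
$$V^+=\{a\in V:\ u_j\cdot s(a)\in S\ \ (j\le H),\quad a\cdot s(a_i)\in S\ \ (i\le h)\}.$$

*Proof.* We treat the two kinds of condition in turn.

*The products $u_j\cdot s(a)$.* Extend $s$ linearly to $\mathcal A$ over $L$. Let $\bar a$ be the class of $a$ in $\mathcal A/V$. For $v\in\mathbb K^M$ put $u(v)=\sum v_lu_l$ and
$$\nu(a\otimes v)=\big(u(v)\cdot s(a),\ v\otimes\bar a\big).$$
The target has dimension at most $4\sigma N+M\theta N/8$. By (G), the cross $\mathcal C_e$ has defect $o(N)$ over $L(u)$. Lemma 3.3 gives $G$ of codimension at most $8\sigma/\theta+M/4\le H$, and $\mathcal A'$ of codimension $o(N)$.

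For $a\in\mathcal A'\cap V$ and $v\in G$ we obtain $u(v)\cdot s(a)=\sum_l u_l\cdot s(c_l)$ with $c_l\in\mathcal C_e$. The second component of $\nu$ forces $c_l\in V$.

Change basis so that $u_1,\dots,u_H$ lie in $u(G)$ and have increasing levels. Declare the new coefficients parameters. The conditions $u_j\cdot s(a)\in S$, $j\le H$, now have codimension $o(N)$ in $V$. In particular,
$$\sum_{j\le H}u_j\cdot s(V)\subset_{o(N)}S. \tag{5.5}$$

*The products $a\cdot s(a_i)$.* If $u_j$ has level $m$, then $\mathcal A_m\supseteq\mathcal C'$. By (G), $u_j$ has defect $o(N)$ in $\mathcal A_m$ over the field generated by $L$, the data (a), and $u_1,\dots,u_{j-1}$.

Apply Lemma 3.2 to the map $(u,a)\mapsto u\cdot s(a)$. It gives $V_0\subseteq V$, defined over $L(u)$, of codimension at most $4\sigma N/H\le\eta N$. It also gives $\mathcal C''\subseteq\mathcal C'$ of codimension $o(N)$ with
$$\mathcal C''\cdot s(V_0)\subseteq\sum_{j\le H}u_j\cdot s(V). \tag{5.6}$$

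Let $y_1,\dots,y_{2h}$ be the images of the stage-$e$ matrices in (d) under a projection $\mathcal A\to V_0$ defined over $L(u)$. By (G), the vectors of $\mathcal C'$ have defect $o(N)$ over $L$. Also by (G), the $y_j$ have transcendence degree at least $2h\dim V_0-o(N)$ over $L$ and these vectors. Over $L$ alone, the $y_j$ have transcendence degree at most $2h\dim V$. Therefore the vectors of $\mathcal C'$ have defect at most
$$c=8h\sigma N/H+o(N)$$
over $L(y)$.

Apply Lemma 3.3 to $\mathcal C'$ and the map $a\otimes v\mapsto a\cdot s(\sum v_jy_j)$. It gives $G'\subseteq\mathbb K^{2h}$ of codimension at most $8\sigma/\theta'^2\le h$. It also gives $\mathcal A''$ of codimension at most
$$8c/\theta'+o(N)\le\eta N/2+o(N).$$

Choose $h$ independent vectors in $G'$ and declare their entries parameters. Let $a_1,\dots,a_h$ be the corresponding combinations of the $y_j$. Property (2) follows from (G). By (5.5) and (5.6),
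$$\mathcal A''\cdot s(a_i)\subseteq\sum_{j\le 2h}\mathcal C'\cdot s(y_j)\subset_{o(N)}S .$$
Restricting $\mathcal A''$ by a further codimension $o(N)$ proves (3). ∎

### 5.3. The next system

The new system has the following unknowns, for $i\le h$, $j\le H$ and $l\le M$:

- an element $\beta\in\mathcal B\otimes\Lambda^p$;
- chains $\gamma^0$, $m_{li}$, $m'_{lj}$ of degree $p$ for the old system;
- chains $\gamma_i$, $\gamma'_j$ of degree $p-1$ for the old system.

The unknown $\beta$ has depth zero. The depths in $\gamma_i$ and $\gamma'_j$ are raised by one. The equations are
$$\begin{aligned}
(\partial-d)\gamma^0&=0,&\qquad \partial\beta&=\textstyle\sum_i s(a_i)\cdot\gamma_i,\\
(\partial+d)\gamma_i&=0,& (\partial-d)m_{li}&=u_l\cdot\gamma_i,\\
(\partial+d)\gamma'_j&=0,& (\partial-d)m'_{lj}&=u_l\cdot\gamma'_j .
\end{aligned} \tag{5.7}$$
The new output is
$$o\gamma^0+\beta+\sum_j o\,m'_{jj}.$$

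For $a\in V^+$, choose $c_{li},c'_{lj}\in V\cap\mathcal C_e$, linearly in $a$, such that
$$a\cdot s(a_i)=\sum_lu_l\cdot s(c_{li}),\qquad u_j\cdot s(a)=\sum_lu_l\cdot s(c'_{lj}). \tag{5.8}$$
Let $s^+(a)$ be the row of coefficients of
$$s(a)\cdot\gamma^0+a\cdot\beta-\sum_{l,i}s(c_{li})\cdot m_{li}+\sum_j\Big(s(a)\cdot m'_{jj}-\sum_ls(c'_{lj})\cdot m'_{lj}\Big).$$

Apply $\partial$ to this expression and substitute (5.7). The terms containing $d$ vanish by (5.1), and the rest cancel by (5.8). This is the first reader identity for the new system. The second holds because $s(c)\in\mathcal Z^\sigma$ for every $c\in V\cap\mathcal C_e$.

All choices can be made over the field generated by $L$, the $u_l$, the $a_i$ and $\mathcal C_e$. Hence both conditions of Section 5.2 hold at stage $e+1$.

After stage $\ell-1$, choose $x_1,\dots,x_k$ in the last fan, with distinct levels $j$ such that $j/n$ lies in its interval. Declare their coefficients parameters. At every stage, $(x,u)$ is then an independent tuple in $U^+$. Moreover $x_i\in\mathcal Z$, and Lemma 4.2 applies.

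For a given stage, let $O_p^+$ be the outputs of the next system. Define
$$\mathcal V_p=\Big\{\text{proper cycles in }\sum_is(a_i)\cdot Z_p\Big\},$$
$$\mathcal R_p=\Big\{\beta\in\mathcal B\otimes\Lambda^p:\ \partial\beta\in\sum_is(a_i)\cdot\iota Z_p\Big\}.$$
Thus $\mathcal R_p$ consists of the elements whose boundaries have already been produced. By (5.3), $\iota\mathcal V_{p+1}\subseteq\mathcal V_p$.

**Proposition 5.3.** *At every stage and for every $p$:*

1. *$O_p\subseteq O_p^+$ and $\mathcal R_p\subset_{\eta N}O_p^+$.*
2. *$e_i\wedge\iota O_p\subset_{\eta N}O^+_p$ for each $i$.*
3. *There are $\mathcal A^\flat\subseteq\mathcal A$ of codimension at most $2\ell\eta N$, and $O_p^\flat\subseteq O_p$ of codimension at most $\eta N$, such that the matrix products $\mathcal A^\flat O_p^\flat$, read in $I\otimes\mathbb K^n\otimes\Lambda^p$, lie in $\tau(\mathcal V_p)$.*

*Proof.* Replacing $x_b$ by $x_b+\lambda u_l$ adds $\lambda u_l\iota_b$ to $\partial-d$. By the choice of $U^+$, this raises the rank by at most $\eta'N$. Lemma 3.1(1) shows that $u_l\cdot\iota_b\gamma\in\operatorname{im}(\partial-d)$ for all $\gamma$ in a subspace of $Z_p$ of codimension at most $\eta'N$. Hence
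$$Z^*=\{\gamma\in\iota Z_p:\ u_l\cdot\gamma\in\operatorname{im}(\partial-d)\text{ for all }l\}$$
has codimension at most $kM\eta'N$ in $\iota Z_p$. Whenever the $\gamma_i$ and $\gamma_j'$ lie in $Z^*$, the equations for $m_{li}$ and $m'_{lj}$ in (5.7) are solvable.

(1) The first inclusion comes from $\gamma^0$. On a subspace of $\mathcal R_p$ of codimension at most $hkM\eta'N\le\eta N$, we can write $\partial\beta=\sum s(a_i)\cdot\gamma_i$ with all $\gamma_i\in Z^*$. Such a $\beta$ is an output of (5.7).

(2) Put $S_j=\sum_{a\le j}u_a\cdot\iota Z_p$. Some $j\le H$ has $\dim S_j/S_{j-1}\le c_\sigma N/H$. Compare $\Xi_j(x,u_1,\dots,u_{j-1},x_i)$ with $\Xi_j(x,u_1,\dots,u_j)$, whose arguments are independent. By (5.4) and the choice of $U^+$,
$$\dim(S_{j-1}+x_i\cdot\iota Z_p)\le\dim S_j+\eta'N .$$
Therefore
$$x_i\cdot\gamma=\sum_{j\le H}u_j\cdot\gamma'_j,\qquad\gamma'_j\in Z^*,$$
for all $\gamma$ in a subspace of $\iota Z_p$ of codimension at most $(c_\sigma/H+\eta'+HkM\eta')N\le\eta N$.

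Since $(\partial+d)\gamma=0$, we have $(\partial-d)(e_i\wedge\gamma)=x_i\cdot\gamma$. Solve for the $m'_{lj}$ and put
$$\gamma^0=e_i\wedge\gamma-\sum_jm'_{jj}\in Z_p .$$
Set the other unknowns to zero. This solution of (5.7) has output $e_i\wedge o\gamma$.

(3) By Lemma 5.2(2), we may apply Lemma 3.2 to $(a,\gamma)\mapsto s(a)\cdot\gamma$ on $V_0\times Z_p$. It gives $V'\subseteq V_0$ of codimension $o(N)$, and $Z'\subseteq Z_p$ of codimension at most $c_\sigma N/h\le\eta N$, with
$$s(V')\cdot Z'\subseteq\sum_is(a_i)\cdot Z_p .$$
Let $\mathcal A^\flat$ consist of those $a\in V'$ for which all entries of $s(a)$ vanish on $\Omega$. By Lemma 4.2 this costs a further codimension $o(N)$. Take $O_p^\flat=oZ'$ and use (5.2). ∎

## 6. Closure and the degree count

The output spaces increase inside a space of dimension $O(N)$. At some stage they must therefore be nearly closed under both operations of Section 1.1.

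**Proposition 6.1 (A closed stage).** *Given $\zeta>0$, one can choose $\ell$ and $\eta$ so that, at some stage, there are subspaces $P_0,\dots,P_k\subseteq\mathbb K^n$ with*
$$I\otimes P_p\otimes\Lambda^p\subset_{\zeta N}\tau(\mathcal V_p),\qquad \mathcal R_p\subset_{\zeta N}J\otimes P_p\otimes\Lambda^p. \tag{6.1}$$

*Proof.* We have $\sum_p\dim O_p\le2^kN$ at every stage. So at some stage $\sum_p\dim O_p^+/O_p\le2^kN/\ell$. Put $\xi=2^k/\ell+\eta$. Proposition 5.3 gives
$$\mathcal R_p\subset_{\xi N}O_p,\qquad e_i\wedge\iota_jO_p\subset_{\xi N}O_p .$$

Words of length at most $2k$ in the operators $e_i\wedge\iota_j$ span $\operatorname{End}(\Lambda^p)$. Hence $\operatorname{End}(\Lambda^p)O_p$ contains $O_p$ with codimension $O_k(\xi N)$. This invariant space equals $\mathcal B_p\otimes\Lambda^p$ for a subspace $\mathcal B_p\subseteq\mathcal B$. Thus
$$\mathcal B_p'=\{Y\in\mathcal B_p:Y\otimes\Lambda^p\subseteq O_p^\flat\}$$
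has codimension $O_k(\xi N)$ in $\mathcal B_p$.

By Lemma 3.4, $\mathcal A=\mathcal A^\flat+\mathcal C$ for a cross $\mathcal C$ of size at most $m=\sqrt{2\ell\eta}\,n+1$. Let $\mathcal B_p''$ consist of the $Y\in\mathcal B_p'$ with $g^TY=0$ for all vectors $g$ of this cross. Its codimension in $\mathcal B_p'$ is at most $mn$. Let $P_p$ be the span of the rows of its elements.

Then $\mathcal A\mathcal B_p''=\mathbb K^n\otimes P_p$ and $\dim\mathcal C\mathcal B_p''\le mn$. So Proposition 5.3(3) gives the first inclusion in (6.1), with error $2^kmn$. The second follows from
$$\mathcal R_p\subset_{\xi N}\mathcal B_p\otimes\Lambda^p,\qquad \mathcal B_p''\subseteq J\otimes P_p ,$$
with error $O_k(\xi N+mn)$. Choose $\ell$ large and then $\eta$ small. ∎

*Proof of Theorem 1.1.* Work at the stage given by Proposition 6.1. Below, $E$ denotes any quantity that is $O_k(\zeta N)$. Put
$$Q_p=P_p+\dots+P_{k-1},\qquad Q_k=0,\qquad \Delta_p=\dim Q_p/Q_{p+1}.$$

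By Lemma 2.1, $\mathcal V_k=0$, so $n\dim P_k\le E$. Contracting the first inclusion in (6.1) and using $\iota\mathcal V_{p+1}\subseteq\mathcal V_p$, we obtain
$$I\otimes Q_p\otimes\Lambda^p\subset_E\tau(\mathcal V_p),\qquad \mathcal R_p\subset_EJ\otimes Q_p\otimes\Lambda^p\qquad(0\le p\le k). \tag{6.2}$$
Since $\partial$ vanishes in degree zero, $\mathcal R_0=\mathcal B$. Therefore
$$n\sum_p\Delta_p=n\dim Q_0\ge N-E. \tag{6.3}$$

Define spaces of proper cycles of degree $p$ by
$$\mathcal W_p=\{\xi\in\mathcal V_p:\tau\xi\in I\otimes Q_p\otimes\Lambda^p\}+\partial(J\otimes Q_p\otimes\Lambda^{p+1}).$$
Then $\mathcal W_k=0$. For $p<k$ there is a chain of subspaces
$$\iota\mathcal W_{p+1}\ \subseteq\ \mathcal W'_p:=\iota\mathcal W_{p+1}+\partial(J\otimes Q_p\otimes\Lambda^{p+1})\ \subseteq\ \mathcal W_p .$$

*The first inclusion.* By (5.3),
$$\iota\mathcal W_{p+1}\subseteq\sum_is(a_i)\cdot\iota Z_{p+1}+\partial(J\otimes Q_{p+1}\otimes\Lambda^{p+1}).$$
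So if $\beta\in\mathcal B\otimes\Lambda^{p+1}$ and $\partial\beta\in\iota\mathcal W_{p+1}$, then $\beta\in\mathcal R_{p+1}+J\otimes Q_{p+1}\otimes\Lambda^{p+1}$. By (6.2),
$$\dim\mathcal W'_p/\iota\mathcal W_{p+1}\ \ge\ \dim J\cdot\Delta_p\binom{k}{p+1}-E. \tag{6.4}$$

*The second inclusion.* By (4.1), $\tau$ annihilates $\partial(\mathcal B\otimes\Lambda)$. Hence $\tau(\mathcal W'_p)\subseteq I\otimes Q_{p+1}\otimes\Lambda^p$. On the other hand, (6.2) gives $I\otimes Q_p\otimes\Lambda^p\subset_E\tau(\mathcal W_p)$. Thus
$$\dim\mathcal W_p/\mathcal W'_p\ \ge\ \dim I\cdot\Delta_p\binom kp-E. \tag{6.5}$$

Put $w_p=\dim\mathcal W_p/\binom{k-1}{p}$ for $p<k$, and $w_k=0$. Lemma 2.1, (6.4) and (6.5) give
$$w_p\ \ge\ w_{p+1}+\Delta_p\Big(\frac{k\dim J}{p+1}+\frac{k\dim I}{k-p}\Big)-E. \tag{6.6}$$

Now $\mathcal W_0\subseteq D$, so $w_0\le r$. Sum (6.6) over $p$ and use (1.1) and (6.3):
$$r\ \ge\ (1-2\varepsilon)\frac{4k}{k+1}\,N-O_k(\zeta N).$$
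Letting $\zeta\to0$, then $\varepsilon\to0$ and $k\to\infty$, gives $\lim r/N\ge4$. This contradicts $r\le(4-c)N$. ∎

## 7. Rectangular formats and further consequences

**Theorem 7.1.** *Let $l,m,n\to\infty$ with bounded ratios. Over every field,*
$$R_{\mathbb F}(\langle l,m,n\rangle)\ \ge\ (1-o(1))\,(\sqrt l+\sqrt m)^2\,n .$$
*The same holds after any permutation of $l,m,n$.*

*Proof.* Let $n_0$ and $n_1$ be the least and greatest of the three dimensions, and put $N=n_1^2$. We may again assume $r\le4N$. Take $\mathcal A$ to be the space of $l\times m$ matrices. Lemmas 3.3 and 3.4 hold with $n_1$ in place of $n$.

In Sections 4 and 5, measure levels and cross sizes in units of $n_0$. This changes the constants only by factors depending on the bound for $n_1/n_0$. It gives $\dim I\ge(1-2\varepsilon)l$ and $\dim J\ge(1-2\varepsilon)m$. The argument through (6.6) is otherwise unchanged, and $\sum\Delta_p\ge(1-O(\zeta))n$, with a constant depending on $k$ and the ratio bound.

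By the Cauchy–Schwarz inequality,
$$\frac{km}{p+1}+\frac{kl}{k-p}\ \ge\ \frac{k}{k+1}(\sqrt l+\sqrt m)^2 .$$
Summation gives the bound. Rank is invariant under permutations of the three dimensions. ∎

For example, for fixed $0<\delta\le1$, the format $\langle n,\lfloor\delta n\rfloor,n\rangle$ has rank at least $(1+2\sqrt\delta+\delta-o(1))n^2$. The sum of its three dimensions is only $(1+2\delta+o(1))n^2$.

Rank cannot increase under extension of scalars. So Theorem 1.1 also gives the bound $(4-o(1))N$ for multiplication in every central simple algebra of dimension $N$.

Finally, matrix multiplication is an explicit $N\times N\times N$ tensor with entries $0$ and $1$. Its rank now exceeds the bound $3N-O(\log N)$ for the explicit tensors of [1], and the bound $3.52N$ of Brown and Dobkin over $\mathbb F_2$ [5]. This answers the tensor-rank part of the first open question in [12].

### 7.1. Limits of the argument

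The error term is not explicit, because the stages use a hierarchy of constants and an ultrafilter. The theorem therefore says nothing about a given small $n$. It does not bound border rank either, since the exact identity (4.1) need not hold for an approximating tensor.

The constant $4$ is the minimum of $1/t+1/(1-t)$. It is attained when every row direction has its threshold in the middle degree. A larger constant would require excluding that case, which we have not done. Whether $R_{\mathbb F}(\langle n,n,n\rangle)/n^2$ is unbounded remains open.
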